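\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}{Conjecture}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\gl}{\mathrm{GL}}
\newcommand{\ggl}{\mathfrak{gl}}
\newcommand{\ks}{\mathfrak{S}}
\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\ki}{\mathfrak{i}}
\newcommand{\kC}{\mathfrak{C}}
\newcommand{\kN}{\mathfrak{N}}
\newcommand{\kF}{\mathfrak{F}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
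\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\xx}{\mathscr{X}}
\newcommand{\yy}{\mathscr{Y}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bc}{\mathbf{C}}
\newcommand{\ba}{\mathbf{A}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\lt}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}

\title[Mixed Tate motives and affine Springer fibers]{Mixed Tate motives in quotients of affine Springer fibers for $\mathrm{GL}_n$}
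\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $\gamma\in\ggl_n(\bc[[t]])$ diagonal and regular, let $\yy_\gamma$ be the quotient of the affine Springer fiber $\xx_\gamma$ by its lattice of translations. The Hodge realization of every mixed Tate motive over a number field is, up to a Tate twist, a subquotient of the cohomology of some $\yy_\gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Let $F=\bc((t))$ and $\co=\bc[[t]]$. Let $T$ be the diagonal torus of $G=\gl_n$, and embed $\Lambda=X_*(T)$ in $T(F)$ by $\mu\mapsto t^\mu$. The affine Springer fiber of a regular element $\gamma=\diag(\gamma_1,\dots,\gamma_n)\in\kt(\co)$ is
$$
\xx_\gamma=\{g\in G(F)/G(\co)\mid \Ad(g^{-1})\gamma\in\kg(\co)\},
$$
with its reduced structure. Kazhdan and Lusztig \cite{KL} showed that $\Lambda$ acts freely on it and that
$$
\yy_\gamma=\Lambda\backslash\xx_\gamma
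$$
is a projective variety. By Laumon \cite{La}, $\yy_\gamma$ is homeomorphic to the compactified Jacobian of a rational curve whose only singularity is $\prod_i(y-\gamma_i(t))=0$. Over a finite field, it is the variety whose points are counted by the orbital integral of $\gamma$. Goresky, Kottwitz and MacPherson \cite{GKM1} studied its cohomology by means of the following conjecture.

\begin{conj}[Goresky--Kottwitz--MacPherson]\label{purity}
The homology of $\xx_\gamma$ is pure.
\end{conj}

They proved it for equivalued $\gamma$ in \cite{GKM2}. Lucarelli \cite{Lu} proved it for $n=3$ and Chen \cite{C} for $n=4$, by constructing affine pavings. In these cases $H^*(\yy_\gamma)$ is an iterated extension of Tate structures. For all $n$, Kivinen and Tsai \cite{KT} showed that the point counts are polynomials in $q$. Neither the pavings nor the point counts say which extensions occur in $H^*(\yy_\gamma)$. This is the question that we treat.

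\begin{example}\label{cubic}
For $\gamma=\diag(t,-t)$, each connected component of $\xx_\gamma$ is an infinite chain of projective lines, and $\yy_\gamma$ is a nodal cubic. Its cohomology groups in degrees $0,1,2$ are $\bq$, $\bq$, $\bq(-1)$.
\end{example}

The periods of the $1$-motives attached to a rational curve are logarithms, so one might expect nothing more in $H^*(\yy_\gamma)$. Our main result is that there is no restriction at all.

\begin{thm}\label{main}
Let $K\subset\bc$ be a number field, and let $M$ be the Hodge realization of a mixed Tate motive over $K$ with rational coefficients. There exist integers $n,j,m$ and a regular diagonal $\gamma\in\ggl_n(K[t])$ such that $M(-m)$ is a subquotient of $H^j(\yy_\gamma,\bq)$.
\end{thm}

For a finite set $S\subset\bc$, let $\Pi(S;x,y)$ be the completion of $\bq[\pi_1(\bc\smallsetminus S;x,y)]$ with respect to the augmentation ideal $I$. Its truncations $\Pi/I^r\Pi$ are mixed Hodge structures whose periods are the multiple polylogarithms \cite{DG,Go}. Kupers, Rudenko and Sierra \cite[Corollary B]{KRS2} proved that the class of every framed mixed Tate motive over a number field $K$ is a linear combination of motivic multiple polylogarithms over $K$. This reduces Theorem \ref{main} to the next theorem. For motives over $\bz$, which give the multiple zeta values, Brown's theorem \cite{Br} suffices.

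\begin{thm}\label{poly}
Let $K$ be any subfield of $\bc$, let $S\subset K$ be finite, and let $x,y$ be $K$-rational base points of $\ba^1\smallsetminus S$, ordinary or tangential. The conclusion of Theorem \ref{main} holds for every truncation $M$ of $\Pi(S;x,y)$.
\end{thm}

The polylogarithms come from monodromy. We use elements
\begin{equation}\label{gamma}
\gamma(z)=\diag\big(t^{d_1},\dots,t^{d_p},\ z_1t^{d},\dots,z_Lt^{d},\ t^{d_{p+L+1}},\dots,t^{d_n}\big),
\end{equation}
where $d_1>\dots>d_p>d>d_{p+L+1}>\dots>d_n$, and $z$ runs over the space $U$ of $L$-tuples of distinct nonzero numbers. Let $\pi=\pi_1(\bc\smallsetminus\{0,z_2,\dots,z_L\},z_1)\subset\pi_1(U,z)$. The graded algebra $\bigoplus I^r/I^{r+1}$ of $\bq[\pi]$ is free on letters $e_0,e_2,\dots,e_L$, one for each puncture.

\begin{thm}\label{mono}
For each $L\ge2$, one can choose $n$, $p$ and the exponents in \eqref{gamma} so that the following holds. The groups $H_*(\yy_{\gamma(z)},\bq)$ form a unipotent local system on $U$. If $f\in I^{L-1}$ acts on it by zero, then every word obtained by permuting the letters of $e_2e_3\cdots e_L$ has coefficient zero in the class of $f$ in $I^{L-1}/I^L$.
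\end{thm}

The idea is to write $H_*(\yy_{\gamma(z)})$ as coherent cohomology of a flag Hilbert scheme, and to identify the leading term of the monodromy with the Hochschild class of the Cherednik deformation. We then construct a flag of ideals at which long products of these classes can be seen not to vanish.

The link between affine Springer fibers and Hilbert schemes is due to Gorsky, Kivinen and Oblomkov \cite{GKO} and to Boixeda Alvarez and Losev \cite{BL}. The derived flag Hilbert scheme is that of Gorsky, Negu\c{t} and Rasmussen \cite{GNR}. Su \cite{Su} has used excess intersections on Hilbert schemes to find odd classes in link homology. We know of no earlier example in which a dilogarithm was shown to occur in $H^*(\yy_\gamma)$. Our results concern $\yy_\gamma$; they neither use nor decide Conjecture \ref{purity}.

\medskip
\textbf{Notations.} In \S\S2--3 the coefficients are $E=\overline{\bq}_\ell$, and Hilbert schemes are taken over $E$. We put
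$$
R_k=E[x_1^{\pm1},\dots,x_k^{\pm1},y_1,\dots,y_k],\qquad H_k=R_k\rtimes\ks_k,\qquad \deg x_i=0,\quad\deg y_i=2.
$$
The field $E$ is an $R_k$-module through $x_i=1$, $y_i=0$. For a product $G$ of general linear groups, $H_G$ is the corresponding tensor product, $W$ is the Weyl group and $\widetilde W=\Lambda\rtimes W$. We write $\mathbf I$ for the standard Iwahori subgroup, $\ki$ for its Lie algebra, and $\mathbf G_v$, $\kg_{v,r}$ for the Moy--Prasad parahorics and lattices. The transposition of $i$ and $j$ is $s_{ij}$. Operators act on linear forms on the right, by composition.

\section{Homology and monodromy in terms of Hecke algebras}

\subsection{Sheaves attached to Moy--Prasad lattices}

We use the sheaf theory of Bouthier, Kazhdan and Varshavsky \cite{BKV}. It gives a stable $\infty$-category of $\ell$-adic sheaves on every stack, pullbacks $f^!$, and dualizing sheaves $\omega$. When $f$ is ind-fp-proper, $f^!$ has a left adjoint $f_!$ which commutes with base change.

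Let $G$ be a product of general linear groups. Let $\kC_G$ be the stack of elements of $\kg(F)$ with integral eigenvalues, modulo $G(F)$. Let $\kN_G\subset\kC_G$ be the topologically nilpotent locus. For a parahoric $\mathbf P$ and a $\mathbf P$-stable lattice $V\subset\kg(F)$, let $V^{\rm int}\subset V$ be the locus of elements with integral eigenvalues. Let $\cS(\mathbf P,V)$ be the $!$-direct image of $\omega$ under $[V^{\rm int}/\mathbf P]\to\kC_G$. Its $!$-fiber at $\gamma$ is the chain complex of
$$
\{g\in G(F)/\mathbf P\mid\Ad(g^{-1})\gamma\in V\}.
$$
The affine Grothendieck--Springer sheaf is $\cS=\cS_G=\cS(\mathbf I,\ki)$. Its pullback under multiplication by $t^N$ is $\cS(\mathbf I,t^{-N}\ki)$. Let $\langle\cS\rangle$ be the subcategory generated by $\cS$ under shifts, cones and direct summands. The following is proved in the appendix.

\begin{prop}\label{gen}
For all $v$ and all $r\ge0$, the sheaf $\cS(\mathbf G_v,\kg_{v,-r})$ lies in $\langle\cS\rangle$.
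\end{prop}

\subsection{Algebras and bimodules}

Let $\widetilde H_G$ be the trigonometric Cherednik algebra without loop rotation. It is the flat deformation of $H_G=E[\widetilde W]\ltimes E[y]$ over $E[c]$, $\deg c=2$, in which
\begin{equation}\label{cher}
s_i\mu-s_i(\mu)s_i=c\,\langle\mu,\alpha_i^\vee\rangle
\end{equation}
for the simple affine reflections $s_i$ and the linear forms $\mu$ in $y$. In each factor, $\alpha_0^\vee$ is minus the highest coroot.

Fix an automorphism $\sigma$ of $\bc$ whose $\ell$-adic cyclotomic character $q$ has infinite order. It acts on every complex attached to data defined over $\bq$. Call such a complex \emph{pure} if its odd cohomology vanishes and $\sigma-q^{-i}$ is locally nilpotent on $H^{2i}$.

For a standard Levi subgroup $M$, let $U_M$ be the set of $z\in\kt$ with centralizer $M$. For $z\in U_M$, let $\iota_z:\kN_M\to\kC_G$ be the map $\gamma\mapsto z+\gamma$. Put
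$$
\cH_G=\RHom(\cS,\cS),\qquad \cB_N=\RHom(\cS,\cS(\mathbf I,t^{-N}\ki)),\qquad \cI_z=\RHom(\cS_M|_{\kN_M},\iota_z^!\cS_G).
$$

\begin{lem}\label{ext}
\begin{enumerate}
\item The algebra $\cH_G$ is pure, has cohomology $H_G$, and is unchanged by restriction to $\kN_G$. Its analogue equivariant for the scaling action of $\gm$ is pure, with cohomology $\widetilde H_G$.
\item The bimodule $\cB_N$ is pure.
\item The sheaf $\iota_z^!\cS_G$ is a finite sum of copies of $\cS_M$. The $\cI_z$ form a local system of $(\cH_G,\cH_M)$-bimodules on $U_M$, whose cohomology is the constant bimodule $H_G$. They are pure for rational $z$.
\end{enumerate}
\end{lem}

\begin{proof}
By adjunction and base change, $\cB_N$ is the equivariant Borel--Moore complex of an affine Steinberg variety. Its Bruhat strata are
$$
\big[(\ki\cap t^{-N}\Ad(w)\ki)/(\mathbf I\cap w\mathbf Iw^{-1})\big],\qquad w\in\widetilde W.
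$$
Each contributes a free module of rank one over $H^*(BT)$, or over $H^*(BT\times B\gm)$, generated by its fundamental class. These classes lie in even degrees, bounded independently of $w$, and in degree $0$ if $N=0$. This gives purity. Each stratum is transverse to the topologically nilpotent part of $\ki$, so restriction to $\kN_G$ changes nothing. For $N=0$, the algebra is generated by Chern classes and the Springer action of $\widetilde W$, with the relations \eqref{cher}. This is the description of the Iwahori Coulomb branch of the adjoint representation in \cite{GKO}.

For (3), consider the open substack of $\kC_M$ where different blocks have no common eigenvalue modulo $t$. There every stable lattice is the direct sum of its intersections with the blocks. So the pullback of $\cS_G$ is a sum of $|W/W_M|$ copies of $\cS_M$. The inclusion of the standard copy commutes with Chern classes. It also commutes with $\widetilde W_M$, and its translates by coset representatives are the other inclusions. Indeed, these are identities between fundamental classes. They can be checked where all eigenvalues are distinct modulo $t$, and there $\widetilde W$ acts by deck transformations. Restricting to $U_M\times\kN_M$ gives (3).
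\end{proof}

Mapping spaces between pure complexes with $\sigma$-action are discrete, since there are no homomorphisms or extensions between different generalized eigenspaces. Cohomology is therefore a fully faithful symmetric monoidal functor on pure complexes. So \emph{pure algebras and modules can all be replaced at once by their cohomology}. This is the usual deduction of formality from purity; see \cite{CH}. We make this replacement from now on, and put $B_N=H^*(\cB_N)$.

\subsection{The homology of $\yy_{\gamma(z)}$}

Fix $p\ge1$, $L\geq 2$, $n\ge p+L$ and $N\ge1$. Put
$$
\mathsf K=\{1,\dots,n\}\smallsetminus\{p+1,\dots,p+L-1\}.
$$
In \eqref{gamma}, give the $k$-th entry the exponent $N\cdot\#\{k'\in\mathsf K\mid k'\ge k\}$. Let $B^{(k)}$ be the bimodule $B_N$ for $\gl_k$ if $k\in\mathsf K$, and let $B^{(k)}=H_k$ otherwise. Define complexes of graded $H_k$-modules by
\begin{equation}\label{chain}
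M_0=E,\qquad M_k=B^{(k)}\lt_{H_{k-1}\otimes R_1}(M_{k-1}\otimes E).
\end{equation}
Let $\mathbf e\in E[\ks_n]$ be the symmetrizer, and let $\bV$ be the homology of $\mathbf eM_n$. We call its homological grading the \emph{Tor degree}.

\begin{prop}\label{formula}
The groups $H_*(\yy_{\gamma(z)},E)$ form a local system on $U$, with fiber $\bV$ at a rational base point. Its monodromy is induced by that of $\cI_z$ for $\gl_p\times\gl_1^L\subset\gl_{p+L}$.
\end{prop}

\begin{proof}
For diagonal $\gamma$, let $\Gamma_\gamma(\mathcal F)$ be the derived $\Lambda$-coinvariants of the $!$-fiber of $\mathcal F$ at $\gamma$. The natural map
$$
\RHom(\cS,\mathcal F)\otimes_{\cH_G}\Gamma_\gamma(\cS)\to\Gamma_\gamma(\mathcal F)
$$
is an isomorphism for $\mathcal F=\cS$, and hence for $\mathcal F\in\langle\cS\rangle$. By Proposition \ref{gen} and Lemma \ref{ext}, we get
$$
\Gamma_{t^N(z+\gamma)}(\cS_G)=\cB_N\otimes_{\cH_G}\cI_z\otimes_{\cH_M}\Gamma_\gamma(\cS_M)
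$$
for topologically nilpotent $\gamma$, in families over $z\in U_M$. The last factor satisfies the K\"unneth formula, and for $\gl_1$ it is the pure module $E$.

The element $\gamma(z)$ is built by steps $\gamma\mapsto t^N(\gamma\oplus1)$ and one step $\gamma\mapsto t^N(\gamma\oplus\diag(z_1,\dots,z_L))$. By formality, $\Gamma_{\gamma(z)}(\cS)=M_n$. Finite Springer theory gives $\mathbf e\cS=\cS(G(\co),\kg(\co))$. Since $\Lambda$ acts freely, $\mathbf eM_n$ computes the homology of $\yy_{\gamma(z)}$.
\end{proof}

\subsection{The leading term of the monodromy}

A loop $g$ in $U_M$ acts on the dg bimodule $\cI_z\simeq H_G$, and it acts trivially on cohomology. All internal degrees are even. So the action has the form
$$
1+\Omega(g)+(\text{terms in }\Ext^4,\Ext^6,\dots),\qquad \Omega(g)\in\Ext^2_{H_G\otimes H_M^{\rm op}}(H_G,H_G),
$$
and $\Omega$ is additive in $g$. Let $c_G\in HH^2(H_G)$ be the class of the deformation $\widetilde H_G/c^2$, and write $c_k$ for $G=\gl_k$. Note that $c_1=0$. For Levi subgroups $M\subset M'\subset G$, the class $c_{M'}$ acts on $H_G=H_G\otimes_{H_{M'}}H_{M'}$.

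\begin{prop}\label{residue}
Let $g$ be a small loop $u\mapsto z^0+uz^1$, $|u|=\mathrm{const}$, with $z^0\in U_{M'}$ and $z^1\in U_M$. Then $\Omega(g)=\varepsilon(c_{M'}-c_M)$ for a universal constant $\varepsilon\ne0$.
\end{prop}

\begin{proof}
Let $C$ be a dg module over an algebra $A$ with zero differential. The first higher operation in a minimal model of $C$ defines a canonical class $k(C)\in\Ext^2_A(H^*C,H^*C)$. If $C$ is the homotopy fiber of $g-1$, its cohomology consists of two copies of $H_G$, and $k(C)=\pm\Omega(g)$. In particular $\Omega(g)$ does not depend on the base point.

We first reduce to $M'=G$. We may take $z^0$ rational. Pull back $\kC_{M'}$ to the strict henselization at $z^0$ of the space of characteristic polynomials modulo $t$. There $\cS_G$ is a sum of copies of $\cS_{M'}$. The endomorphism algebra of $\cS_{M'}$ is still $\cH_{M'}$, because the affine spaces in the proof of Lemma \ref{ext} remain acyclic. Thus near $z^0$ we have
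$$
\cI_z^{M\subset G}=\cI_{z^0}^{M'\subset G}\otimes_{\cH_{M'}}\cI_{z-z^0}^{M\subset M'}.
$$
The first factor is constant, and free as a right module. So we may assume $M'=G$ and $z^0=0$.

The map $\iota:\gm\times\kN_M\to\kC_G$, $(u,\gamma)\mapsto uz^1+\gamma$, commutes with scaling, and scaling is free on its source. Hence the equivariant complex $\RHom_{\gm}(\omega\boxtimes\cS_M,\iota^!\cS_G)$ is pure with cohomology $H_G$. By formality it is the module $H_G$ over $\widetilde H_G\otimes_{E[c]}\widetilde H_M^{\rm op}$, with $c$ acting by zero. Forgetting equivariance gives
$$
C=R\Gamma(\gm,\cI)=H_G\lt_{E[c]}E.
$$
For such a complex, $k(C)$ is the Eisenbud class of $H_G$, that is, the obstruction to deforming this bimodule over $E[c]/c^2$. The obstruction is the difference between the left and right deformation classes, namely $c_G-c_M$.
\end{proof}

The Ext algebra of the $H_L$-module $H_L\otimes_{R_L}E$ is
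$$
\textstyle\bigwedge[\theta_1,\eta_1,\dots,\theta_L,\eta_L]\rtimes\ks_L,
$$
where $\theta_i,\eta_i$ are dual to $x_i-1,y_i$. Put
$$
\nu_{ij}=(\theta_i-\theta_j)(\eta_i-\eta_j),\qquad\Theta=\theta_1\eta_1\cdots\theta_L\eta_L.
$$

\begin{lem}\label{class}
\begin{enumerate}
\item The class $c_k$ vanishes after inverting $\prod_{i\ne j}(y_i-y_j)$.
\item The class $c_2$ acts on $H_2\otimes_{R_2}E$ by a nonzero multiple of $s_{12}\nu_{12}$.
\end{enumerate}
\end{lem}

\begin{proof}
After this localization, the usual intertwiners $(\alpha_i-c)^{-1}(\alpha_is_i-c)$ trivialize the deformation modulo $c^2$. This gives (1).

For (2), restrict $c_2$ to $HH^2(R_2,R_2)\oplus HH^2(R_2,R_2s_{12})$. The first summand is torsion free, so the first component vanishes by (1). Formally at $x=1$, $y=0$, split $R_2$ into two coordinates fixed by $s_{12}$ and two coordinates negated by it. In the second factor, the diagonal and the graph of $s_{12}$ are transverse, so their Ext groups are concentrated in degree $2$. The second component therefore acts on $E$ by a multiple of the top Ext class of that factor, which is $\nu_{12}$.

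If the multiple were zero, the summand $E$ of $H_2\otimes_{R_2}E$ on which $\widetilde W$ acts trivially would deform over $E[c]/c^2$. In the deformation $s_0=s_1=1$. Then \eqref{cher} gives both $y_1-y_2=c$ and $y_1-y_2=-c$, which is impossible.
\end{proof}

The operators $\theta_i,\eta_i$ and the group $\ks_L$ act on $\bV$ through the steps $p+1,\dots,p+L$ of \eqref{chain}. Put $z_0=0$. For $0\le i\ne j\le L$, let $\Omega_{ij}=\Omega_{ji}\in\End(\bV)$ be the leading term of the loop around $z_i=z_j$.

\begin{cor}\label{skein}
The loop around $z_i=z_j$ acts on $\bV$ by $1+\Omega_{ij}+\cdots$, where $\Omega_{ij}$ lowers the Tor degree by $2$ and the other terms lower it by more. Moreover:
\begin{enumerate}
\item the $\Omega_{ij}$ commute with all $\theta_k,\eta_k$, and $w\Omega_{ij}w^{-1}=\Omega_{w(i)w(j)}$ for $w\in\ks_L$;
\item $\Omega_{ij}=\kappa s_{ij}\nu_{ij}$ for $i,j\ge1$, with a constant $\kappa\ne0$;
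\item $\sum_{0\le i<j\le a}\Omega_{ij}=\varepsilon(c_{p+a}-c_p)$, where $c_k$ acts at step $k$ of \eqref{chain}.
\end{enumerate}
\end{cor}

\begin{proof}
The $\Omega_{ij}$ act on the bimodule $H_{p+L}$, while $\theta_k,\eta_k$ act on the module with which it is tensored. So they commute. The other assertions follow from Propositions \ref{formula} and \ref{residue} and Lemma \ref{class}.
\end{proof}

\section{Flag Hilbert schemes}

The aim of this section is to prove the following proposition.

\begin{prop}\label{form}
For each $L\ge2$, one can choose $p,n,N$ and a nonzero linear form $\lambda$ on $\bV$ such that:
\begin{enumerate}
\item $\lambda\sum_{0\le i<a}\Omega_{ia}=0$ for $a=1,\dots,L$;
\item $\mu\Theta\ne0$ for every nonzero $\mu$ in the span of the forms $\lambda w$, $w\in\ks_L$.
\end{enumerate}
\end{prop}

\subsection{Passage to the Hilbert scheme}

Let $\Sigma=\gm\times\ba^1$ and $o=(1,0)$. Let $\Hilb_k$ be the Hilbert scheme of $k$ points of $\Sigma$, and let $\cP_k$ be its Procesi bundle. We use three known results.

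(a) We have $\End(\cP_k)=H_k$, and $\cP_k\lt_{H_k}-$ is an equivalence $D^b(H_k)\simeq D^b(\Hilb_k)$ \cite{BKR,H2}.

(b) If $\cP_{k-1}$ is pulled back to the nested Hilbert scheme $\Hilb_{k-1,k}$, its derived direct image on $\Hilb_k$ is $\cP_k$, compatibly with $H_{k-1}\otimes R_1$ \cite[\S3]{H1}. So induction from $H_{k-1}\otimes R_1$ to $H_k$ corresponds to pull and push along
$$
\Hilb_{k-1}\times\Sigma\leftarrow\Hilb_{k-1,k}\to\Hilb_k.
$$

(c) Let $z\in\kt$ be regular, and consider the $T$-equivariant Borel--Moore homology of the Springer fiber of $t^Nz$ in the affine flag variety. Chern classes and Springer operators act on the left. The ring $H^*(BT)$, the lattice $\Lambda$ and the monodromy act on the right. After completion at $x=1$, this $H_k$-bimodule is isomorphic to $\Hom(\cP_k,\cP_k(N))$ \cite[Theorem 1.1]{BL}.

The bimodule in (c) is $B_N$. Indeed, it is the cohomology of $\cB_N\otimes_{\cH_G}\cI_z$ for $M=T$, and the operators on the right act through $H^*(\cI_z)=H_k$ by right multiplication. Depending on conventions, both actions of $\ks_k$ in (c) may be twisted by the sign. This twist commutes with induction. It only changes the sign of $\kappa$ and replaces $\mathbf e$ by the antisymmetrizer.

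Take $N$ so large that $\mathcal End(\cP_k)(N)$ has no higher cohomology for $k\le n$. On modules supported at $o$, the functor $B_N\lt-$ then corresponds to tensoring with $\co(N)$. So \eqref{chain} becomes
$$
\bV=H^*(\kF,\cL).
$$
Here $\kF$ is the derived fiber product of the $\Hilb_{k-1,k}$, $k\le n$, over the $\Hilb_k$, restricted in the derived sense to $(o,\dots,o)\in\Sigma^n$. The line bundle $\cL$ is $\bigotimes_{k\in\mathsf K}\co_{\Hilb_k}(N)$, twisted by a fixed line bundle on $\Hilb_n$ coming from $\mathbf e$.

We recall the equations of $\kF$, as in \cite{GNR}. A point of $\Hilb_k$ is given by the commuting matrices $X,Y$ of $x-1,y$ and a cyclic vector. Adding a row presents $\Hilb_{k,k+1}$ by $k$ equations in a $\mathbf P^k$-bundle over $\Hilb_k\times\Sigma$. Since $\dim\Hilb_{k,k+1}=2k+2$, they form a regular sequence. Hence $\co_\kF$ is the Koszul complex of the $\binom n2$ entries of $[X,Y]$ below the diagonal. It lives on the variety of strictly lower triangular pairs with a cyclic vector, modulo the Borel subgroup.

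We now separate the block of size $L$. Put $\kl=\ggl_L$. Let $P\subset\gl_n$ be the lower parabolic subgroup with Levi factor $\gl_1^p\times\gl_L\times\gl_1^{n-p-L}$. Let $Z$ be the variety of pairs $X,Y\in\operatorname{Lie}(P)$ with zero components in the factors $\ggl_1$, together with a cyclic vector. Taking the large diagonal block gives a map $Z\to\kl^2$. Let $\mathcal A$ be the Koszul algebra on $Z$ of the entries of $[X,Y]$ below the diagonal blocks.

Let $\mathrm{Fl}$ be the flag variety of $\gl_L$, with its bundles of Borel subalgebras $\kb$ and nilradicals $\kn$. Put
$$
\cR=R\Gamma\big(\mathrm{Fl},\ \operatorname{Sym}(\kb^*\oplus\kb^*)\otimes\textstyle\bigwedge\kn^*\big),
$$
with the Koszul differential of the commutator $\kb\times\kb\to\kn$. It is a complex of modules over $E[\kl^2]$, and over the polynomial ring $R$ in the $2L$ diagonal entries. Let $\mathcal E$ be the derived direct image of $\co_\kF$ on $Z/P$. By base change,
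\begin{equation}\label{local}
\bV=H^*(Z/P,\mathcal E\otimes\cL),\qquad \mathcal E|_Z=\mathcal A\lt_{E[\kl^2]}\cR\lt_RE.
\end{equation}
The operators $\theta_i,\eta_i$ act on the last factor. By Ginzburg's theorem \cite{Gi}, $\cR$ is concentrated in degree zero. It is the coordinate ring of the normalized isospectral commuting variety, which is irreducible. In particular $\ks_L$ acts on $\cR$, commuting with $E[\kl^2]$ and $\gl_L$.

\begin{lem}\label{sym}
Up to the sign character, the action of $\ks_L$ on \eqref{local} is induced by its action on $\cR$.
\end{lem}

\begin{proof}
The action comes from one on the kernel $\mathcal K$ on $\Hilb_p\times\Hilb_{p+L}$ of the functor $H_{p+L}\otimes_{H_p}-$. Choose bases. Then $\mathcal K$ is the derived pullback of $\cR$ to the following space: it consists of the cyclic triangular pairs with blocks of sizes $p,L$, whose first block is a point $J\in\Hilb_p$, and whose commutator has zero off-diagonal block.

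This space is smooth over $\kl^2$ at any point where the second block defines a module $Q$. Indeed, the derivative of the equations in the off-diagonal entries of $X,Y$ has cokernel $\Ext^2(\co_\Sigma/J,Q)=\Ext^1(J,Q)$. The tangent space $\Ext^1(J,J)$ of $\Hilb_p$ maps onto this cokernel, since $J\to Q$ is onto and $J$ has projective dimension one.

So $\mathcal K$ is a sheaf, and its sections are determined on the locus where $Q$ is supported at $L$ distinct points. By the irreducibility of the $\Hilb_{k,k+1}$, we may also require these points to avoid the support of $\co_\Sigma/J$. There both actions permute the $L$ points, so they agree everywhere. Finally, \eqref{local} is obtained from $\mathcal K$ by pullback and by tensoring with the Koszul complexes of the remaining equations.
\end{proof}

\begin{lem}\label{ghost}
Let $f\in\kF$. If a linear form $\lambda$ on $\bV$ factors through restriction to every neighborhood of $f$, then it satisfies Proposition \ref{form}(1).
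\end{lem}

\begin{proof}
View $c_k$ in $HH^2(\Hilb_k)$ by (a). Its image in $H^0(\bigwedge^2T_{\Hilb_k})$ vanishes on a dense open set by Lemma \ref{class}(1), and hence everywhere. So $c_k$ restricts to zero on each affine open subset. Choose an affine neighborhood of the image of $f$ in each $\Hilb_k$. By naturality, restriction to their common inverse image in $\kF$ kills the image of each $c_k$ in $\bV$. Now subtract consecutive identities in Corollary \ref{skein}(3).
\end{proof}

\subsection{A technical proposition}

\begin{prop}\label{rigid}
For suitable $p$ and $n$, there is a point $\zeta\in Z$ with $[X,Y]=0$ such that all the coordinates of $\kl^2$ vanish in the local ring $H_0(\mathcal A)_\zeta$.
\end{prop}

\begin{proof}
Let $m=2L$ and $\mathsf W=E^m\oplus E^m$, and let $k$ be large. Our parameters are an endomorphism $D$ of $\mathsf W$, subspaces $A_j\subset\mathsf W$ of dimension $m$ for $-k\le j\le k+1$, and flags in $A_j$ for $j\le k$ and in $C_j=\mathsf W/A_j$ for $j>-k$. All flags are complete, except that the smallest nonzero member $Q$ of the flag in $C_1$ has dimension $L$. The parameters form an irreducible variety.

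Let $\mathsf M=\bigoplus_{j=-k}^{k+1}\mathsf M_j$, with $\mathsf M_{-k}=A_{-k}$, $\mathsf M_{k+1}=C_{k+1}$, and $\mathsf M_j=\mathsf W$ otherwise. Let $X,Y:\mathsf M_j\to\mathsf M_{j+1}$ be induced by $1$ and $D$. They commute. The subspaces and flags refine the filtration by degree to a filtration by submodules. Its quotients are $Q$ and lines.

Suppose that $\mathsf M$ has $s\ge2$ generators and is killed by $\mathfrak m^r$, where $\mathfrak m=(X,Y)$. The ideal $J=(X^r,Y^r)^{s-1}$ has $s$ generators, and its syzygies have coefficients in $\mathfrak m^r$. Hence $\mathsf M\simeq J/J'$ for some ideal $J'$. Add a composition series of $E[X,Y]/J$, and choose an adapted basis of $E[X,Y]/J'$ which is homogeneous on $\mathsf M$. This defines $n$, $p$ and $\zeta$, the large block being $Q$.

Over $H_0(\mathcal A)_\zeta$, the universal matrices on $\mathsf M$ have components $X_i,Y_i$ of degrees $i\ge0$ only. The part of degree one of their commutator gives the exact equation
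$$
[X_0,Y_1]+[X_1,Y_0]=0.
$$
It is linear in $X_0,Y_0$. Since the ring is local, we get $X_0=Y_0=0$ as soon as this linear system is injective at the closed point. There it reads
\begin{equation}\label{system}
X^{(j+1)}D-Y^{(j+1)}=DX^{(j)}-Y^{(j)}.
\end{equation}
The unknowns $X^{(j)},Y^{(j)}\in\End(\mathsf M_j)$ preserve the filtration and vanish on its one-dimensional quotients. We show that for general parameters the only solution is zero.

\emph{The layers $j\le0$.} Keep only the equations between these layers, and forget the flag in $A_0$. There are always the solutions
\begin{equation}\label{past}
X^{(j)}=Y^{(j)}=0\ \ (j<0),\qquad X^{(0)}\mathsf W\subset A_0,\qquad Y^{(0)}=X^{(0)}D.
\end{equation}
They form a space of dimension $2m^2$. We claim that for general parameters there are no others. By semicontinuity it suffices to give one example.

Let $D$ be the projection on the second summand, and let $A_j=\{(v,s_jv)\}$ with $s_j\in E^\times$. Identify $A_j$ with $E^m$ by the first projection, and $C_j$ with $E^m$ by $(v,v')\mapsto v'-s_jv$. Put $\Xi=X-Y$, and use a prime for the next layer. In block form \eqref{system} says
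$$
Y'_{11}=Y_{11},\qquad \Xi'_{22}=\Xi_{22},\qquad \Xi'_{12}=-Y_{12},\qquad Y'_{21}=-\Xi_{21}.
$$
Let $\alpha$ and $\beta$ be the common values of $Y_{11}$ and $\Xi_{22}$. The maps induced on $A_j$ and $C_{j+1}$ are
$$
Y_A=\alpha+s_jY_{12},\quad \Xi_A=\beta+s_j^{-1}\Xi_{21},\quad \Xi_C=\beta-s_{j+1}\Xi'_{12},\quad Y_C=\alpha-s_{j+1}^{-1}Y'_{21}.
$$
With $r_j=s_{j+1}/s_j$, we obtain
\begin{equation}\label{probe}
\beta-r_j\alpha=\Xi_C-r_jY_A=\Xi_A-r_jY_C.
\end{equation}
For $j=-k$, the same identities follow by evaluating \eqref{system} on $(v,s_jv)$.

Choose the flags of $A_j$ and $C_{j+1}$ to be opposite, with common Cartan subalgebra $\kt_j\subset\ggl_m$. By \eqref{probe}, $\beta-r_j\alpha$ is orthogonal to $\kt_j$ for the trace form. Take $r_j\in\{1,2\}$, in such a way that for each of the two values the corresponding $\kt_j$ span $\ggl_m$. Then $\alpha=\beta=0$. Opposite nilradicals meet in zero, so \eqref{probe} gives $Y_A=\Xi_A=Y_C=\Xi_C=0$. The formulas for these four maps, and the stability of $A_j$, now give \eqref{past}.

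\emph{The layers $j\ge1$.} By transposition, for general parameters every solution satisfies
$$
X^{(j)}=Y^{(j)}=0\ \ (j>1),\qquad X^{(1)}A_1=0,\qquad Y^{(1)}=DX^{(1)}.
$$

\emph{The layers $0$ and $1$.} We are left with a linear system in $X^{(0)}\in\Hom(\mathsf W,A_0)$ and $X^{(1)}\in\Hom(C_1,\mathsf W)$. It is again enough to make it injective for one choice of parameters.

Equation \eqref{system} for $j=0$ says that $a=X^{(0)}+X^{(1)}$ commutes with $D$. Also $aA_1\subset A_0$. Take $D,A_0,A_1$ general, so that $a$ is diagonal in an eigenbasis of $D$. Suppose that $a$ has rank $r>0$. Then $aA_1$ has dimension $\min(r,m)$, and it lies in $A_0\cap a\mathsf W$, of dimension $\max(0,r-m)$. So $a$ is invertible, and $A_0$ is in the torus orbit of $A_1$. This orbit has dimension at most $2m-1<m^2$, which contradicts generality. Hence $a=0$.

Identify $C_1$ with $A_0$. Then $\phi=X^{(0)}=-X^{(1)}$ kills $A_1$ and is an endomorphism of $A_0$. On $C_1$, the maps $X^{(1)},Y^{(1)}$ induce $-\phi,-\delta\phi$, where $\delta$ is $D|_{A_0}$ followed by projection along $A_1$. By generality $\delta$ has a cyclic vector $v$. Take $Q=\langle v,\delta^2v,\dots,\delta^{2L-2}v\rangle$, so that $\delta:Q\to A_0/Q$ is injective. Extend a basis of $Q$ to a basis $v_1,\dots,v_m$. Use the flag $\langle v_1,\dots,v_i\rangle$, $i\ge L$, in $C_1$, and the flag $\langle v_i,\dots,v_m\rangle$ in $A_0$. The flag conditions force $\phi v_i=0$ for $i>L$, as well as $\phi Q\subset Q$ and $\delta\phi Q\subset Q$. Thus $\phi=0$.

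We have shown that $X_0=Y_0=0$ in $H_0(\mathcal A)_\zeta$. In particular the blocks on $Q$ vanish.
\end{proof}

Fix such $p,n,\zeta$. Put $\cR_0=E\lt_{E[\kl^2]}\cR$, and let $\bW$ be the homology of $\cR_0\lt_RE$. Evaluation at $\zeta$ gives a map $\bV\to\bW$. It commutes with $\theta_i,\eta_i$, and with $\ks_L$ by Lemma \ref{sym}.

\begin{cor}\label{onto}
For $N$ large, the map $\bV\to\bW$ is surjective.
\end{cor}

\begin{proof}
The coordinates of $\kl^2$ are boundaries in $\mathcal A_\zeta$. So their Koszul algebra maps to $\mathcal A_\zeta$, and this splits $\mathcal A_\zeta\to E$ in the derived category of $E[\kl^2]$-modules. By \eqref{local}, the stalks of the cohomology sheaves of $\mathcal E$ map onto $\bW$.

These sheaves are coherent and finite in number. They are supported on the projective variety of partial flags of ideals supported at $o$, on which $\bigotimes_{k\in\mathsf K}\co_{\Hilb_k}(1)$ is ample. For $N$ large, their twists by $\cL$ have no higher cohomology and are generated by global sections. The assertion follows.
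\end{proof}

\subsection{The fiber at the origin}

Let $h=\dim\mathrm{Fl}$, and let $\rho$ be the half sum of the positive roots of $\gl_L$. Give the coordinates of $\kl^2$ and the generators of $R$ weight one. Resolving $E$ by a Koszul complex, we see that $\cR_0$ is $R\Gamma$ of a filtered complex on $\mathrm{Fl}$. Its graded pieces are
$$
\textstyle\bigwedge^i\kn\otimes\bigwedge^j\kn\otimes\bigwedge^k\kn^*,
$$
in homological degree $i+j+k$ and weight $i+j+2k$. This complex has the quotient $\bigwedge^h\kn^*[h]=\co(2\rho)[h]$, on which $R$ acts through $E$. Let $V_{2\rho}=H^0(\mathrm{Fl},\co(2\rho))$.

\begin{lem}\label{bott}
As a complex of $R$-modules, the $V_{2\rho}$-isotypic summand of $\cR_0$ is a sum of copies of $E[h]$. Its homology maps onto $H^0(\mathrm{Fl},\co(2\rho))$.
\end{lem}

\begin{proof}
Refine the filtration to one by line bundles $\co(\chi)$. They are indexed by three sets $\Phi_1,\Phi_2,\Phi_3$ of positive roots, of sizes $i,j,k$, and
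$$
\chi+\rho=\Big(\rho-\sum_{\Phi_1}\alpha\Big)+\Big(\rho-\sum_{\Phi_2}\alpha\Big)+\Big(\sum_{\Phi_3}\alpha-\rho\Big).
$$
Each term is a weight of the representation of highest weight $\rho$, so it has length at most $|\rho|$. By Borel--Weil--Bott, $V_{2\rho}$ occurs only when $\chi+\rho=3w\rho$ for some $w$, and then in cohomological degree $l(w)$. In that case each term equals $w\rho$, so $i=j=l(w)$ and $k=h-l(w)$.

Every contribution therefore has homological degree $h$ and weight $2h$. So all connecting maps vanish on this isotypic part, and the generators of $R$ act on its homology by zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{form}]
Define a form on $\bW$ by passing to the quotient $\co(2\rho)[h]$, applying the augmentation $E\lt_RE\to E$, and evaluating at a point of $\mathrm{Fl}$. Let $\lambda$ be its pullback to $\bV$. It is nonzero by Corollary \ref{onto} and Lemma \ref{bott}. It is induced by a map from the Koszul complex $\co_\kF$ to a shifted skyscraper sheaf. So (1) follows from Lemma \ref{ghost}.

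By Lemma \ref{bott}, the $V_{2\rho}$-isotypic part of $\bW$ has the form $\mathbb U\otimes\Tor^R_*(E,E)$. Our form factors through the projection to $\mathbb U\otimes\Tor_0$. So do its translates, because $\ks_L$ commutes with $\gl_L$ and preserves degrees. The operator $\Theta$ maps $\mathbb U\otimes\Tor_{2L}$ isomorphically onto $\mathbb U\otimes\Tor_0$. Together with Corollary \ref{onto}, this gives (2).
\end{proof}

\section{Application to multiple polylogarithms}

\subsection{Proof of Theorem \ref{mono}}

Take $\lambda$ as in Proposition \ref{form}, and put $\lambda_w=\lambda w$. We think of $w(i)$ as the position of the index $i$. By Corollary \ref{skein} and Proposition \ref{form}(1), for $i,j\ge1$ we have
\begin{equation}\label{rules}
\lambda_w\Omega_{ij}=\kappa\,\lambda_{ws_{ij}}\nu_{ij},\qquad
\lambda_w\Omega_{0i}=-\kappa\sum_{j\ge1,\ w(j)<w(i)}\lambda_{ws_{ij}}\nu_{ij}.
\end{equation}

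\begin{lem}\label{indep}
The forms $\lambda_w\Theta$, $w\in\ks_L$, are linearly independent.
\end{lem}

\begin{proof}
By Proposition \ref{form}(2), it suffices to treat a relation $\sum a_w\lambda_w=0$. Fix $i\ne j$, and multiply the relation by $\Omega_{0i}\prod_{k\ne j}\theta_k\eta_k$. In \eqref{rules} only the terms containing $\nu_{ij}$ survive. We get
$$
\sum_{w(j)<w(i)}a_w\lambda_w\,\Theta\,s_{ij}=0.
$$
By Proposition \ref{form}(2) again, $\sum_{w(j)<w(i)}a_w\lambda_w=0$. Repeating this for all pairs isolates any given term $a_w\lambda_w$. Hence $a_w=0$.
\end{proof}

The monodromy is unipotent by Corollary \ref{skein}. Let $f\in I^{L-1}$ act by zero, and let $\bar f$ be its class in $I^{L-1}/I^L$. The part of the action which lowers the Tor degree by $2(L-1)$ is $\bar f(\Omega)$, where $\Omega_{1j}$ is substituted for $e_j$. So $\lambda\bar f(\Omega)\theta_1\eta_1=0$.

Expand this by \eqref{rules}. Each letter exchanges the position of the index $1$ with that of some index $j$. In the presence of $\theta_1\eta_1$, it also multiplies by $\theta_j\eta_j$. In a nonzero term, each of $2,\dots,L$ is therefore used exactly once. The term is a multiple of $\lambda_w\Theta$, where $w$ is a cycle which determines the order of use.

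Consider the order $2,3,\dots,L$. When the index $j$ is used, it is in position $j$, and the index $1$ is in position $j-1$. So this exchange cannot come from the letter $e_0$. The coefficient of the corresponding $\lambda_w\Theta$ is thus $\kappa^{L-1}$ times the coefficient of $e_2\cdots e_L$ in $\bar f$. It vanishes by Lemma \ref{indep}. Starting from $\lambda_w$ with $w(1)=1$ gives the other orders. The assertion passes from the rational base point to all of $U$ by parallel transport. \qed

\subsection{Distinct arguments}

Fix a subfield $K\subset\bc$. Let $\mathcal C_K$ be the category of mixed Hodge structures which satisfy the conclusion of Theorem \ref{main}.

\begin{lem}\label{tannaka}
The category $\mathcal C_K$ contains all $\bq(m)$. It is stable under subquotients, tensor products, direct sums and duals.
\end{lem}

\begin{proof}
For general $a\in K$, we have $\yy_\gamma\times\yy_{\gamma'}=\yy_{\gamma\oplus(a+\gamma')}$. This gives tensor products. Multiplying by the cubic of Example \ref{cubic} lets us replace $(j,m)$ by $(j+1,m)$ or by $(j+2,m+1)$. So any two objects occur with the same $(j,m)$ and $j>0$, and their sum then occurs in a product. Finally, if $M$ has rank $r$, then $M^\vee$ is a Tate twist of $\bigwedge^{r-1}M$.
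\end{proof}

Through $\operatorname{Gr}^W$, mixed Hodge--Tate structures are the finite-dimensional graded modules over a graded pro-nilpotent Lie algebra. By Lemma \ref{tannaka}, those in $\mathcal C_K$ are exactly those killed by a certain graded ideal. Fix a homogeneous element $\xi$ of this ideal, lowering weights by $2d$. To prove Theorem \ref{poly}, we must show that $\xi$ kills every $\Pi(S;x,y)$.

We recall the standard description of this action \cite{DG,Go}. The graded space of $\Pi(S;x,y)$ is the free algebra on letters $e_s$, $s\in S$. The element $\xi$ acts by derivations of the path groupoid, compatibly with filling in punctures. The image $\xi_{x,y}$ of $1$ is a Lie polynomial of degree $d$. In $\Pi(S;x,x)$ we have
\begin{equation}\label{inertia}
\xi(e_s)=[\xi_{x,s},e_s],\qquad s\in S\cup\{\infty\},
\end{equation}
where $e_\infty=-\sum_{s\in S}e_s$, and $\xi_{x,s}$ refers to a tangential base point at $s$.

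Let $\overline\Pi(S;x,y)$ be Milnor's quotient, in which all words with a repeated letter are killed. It is a quotient Hodge structure, since the ideal generated by $e_s$ is the kernel of filling in $s$.

\begin{prop}\label{generic}
Let $x\ne y$ be in $K\smallsetminus S$. Then $\xi$ kills $\overline\Pi(S;x,y)$. If $d\ge2$, it also kills $\overline\Pi(S;x,\infty)$.
\end{prop}

\begin{proof}
Let $x,s_1,\dots,s_{d+1}\in K$ be distinct. After a translation, they are nonzero. Apply Theorem \ref{mono} with $L=d+2$ and $z=(x,s_1,\dots,s_{d+1})$. The varieties $\yy_{\gamma(z)}$ form a proper family \cite{KL,BKV}, whose homology $H$ is a unipotent local system. It is therefore an admissible unipotent variation of mixed Hodge structure. By Hain and Zucker \cite{HZ}, the monodromy map from the completion of $\bq[\pi]$ to $\End(H_z)$ is a morphism of mixed Hodge structures.

Its image lies in $\mathcal C_K$, so it is killed by $\xi$. Hence each $\xi(e_s)$ lies in $\operatorname{Gr}^W$ of its kernel. The weight filtration is the $I$-adic one. So Theorem \ref{mono} shows that $e_{s_1}\cdots e_{s_{d+1}}$ has coefficient zero in $\xi(e_s)$. This coefficient does not depend on the other punctures. Thus $\xi$ kills $\overline\Pi(S;x,x)$ for every $S$.

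Add $y$ to $S$, and let $w$ be a word in distinct letters of $S$. By \eqref{inertia}, the coefficient of $w$ in $\xi_{x,y}$ is that of $we_y$ in $\xi(e_y)$. So it vanishes, which proves the first assertion.

Now use \eqref{inertia} for $s=\infty$. It shows that $e_{s_1}\cdots e_{s_d}$ and $e_{s_2}\cdots e_{s_{d+1}}$ have the same coefficient in $\xi_{x,\infty}$. Since we may enlarge $S$, all words in $d$ distinct letters have the same coefficient. In a Lie polynomial of degree $d\ge2$, the coefficients of the permutations of a word sum to zero. So this common coefficient is zero.
\end{proof}

\subsection{Repeated arguments}

We pass to repeated letters by moving the punctures along lines. This device underlies the decomposition relations of \cite{KRS1}.

\begin{proof}[Proof of Theorem \ref{poly}]
If $d=1$, Proposition \ref{generic} says that $\xi$ kills the Kummer extension of every $(y-s)/(x-s)$, and hence of every element of $K^\times$. All coefficients of the $\xi_{x,y}$, for ordinary or tangential base points, are given by such extensions. So we may assume $d\ge2$.

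Let $x\ne y$ be in $K\smallsetminus S$, and fix $r$. List the elements of $S$ as $a_1,\dots,a_m$, each repeated $r$ times. Put $a_0=x$, $a_{m+1}=y$, and
$$
a_i(v)=va_i+b_i,
$$
with $b_i\in K$ general. If $a_i=a_j$ and $i\neq j$, these two functions never agree. Otherwise they agree at one point $v_{ij}\in K$, and these points are distinct for distinct pairs. Let $S'$ be the set of the $v_{ij}$. The spaces
$$
\cQ_v=\overline\Pi\big(\{a_1(v),\dots,a_m(v)\};a_0(v),a_{m+1}(v)\big)
$$
form an admissible unipotent variation on $\ba^1\smallsetminus S'$. Its connection is given by the differential equation for iterated integrals \cite{Go}:
$$
\mathrm dI(u_0;u_1,\dots,u_k;u_{k+1})=\sum_{j=1}^kI(u_0;u_1,\dots,\widehat{u_j},\dots,u_k;u_{k+1})\ \mathrm d\log\frac{u_{j+1}-u_j}{u_{j-1}-u_j}.
$$
The transpose of the residue at $v_{ij}$ thus acts only when both indices $i,j$ are present, and it deletes one of them. Since our words have distinct letters, a product of residues in which some $v_{ij}$ occurs twice is zero.

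For $v_0\in K\smallsetminus S'$, parallel transport therefore gives a surjection of mixed Hodge structures
$$
\overline\Pi(S';v_0,\infty)\otimes\cQ_{v_0}\to\cQ_\infty
$$
onto the limit structure. By Proposition \ref{generic}, $\xi$ kills both factors. So it kills $\cQ_\infty$.

As $v\to\infty$, the rescaled points $a_i(v)/v$ tend to $a_i$. Iterated integrals along paths which avoid small discs around $S$ converge. These paths thus define a morphism of mixed Hodge structures $\Pi(S;x,y)\to\cQ_\infty$. On graded spaces it is given by $e_s\mapsto\sum_{a_i=s}e_i$, so it is injective in degrees at most $r$. As $r$ is arbitrary, $\xi$ kills $\Pi(S;x,y)$.

In particular $\xi(e_s)=0$ for $s\in S\cup\{\infty\}$. A Lie polynomial of degree $d\ge2$ which commutes with $e_s$ is zero. So $\xi_{x,s}=0$ by \eqref{inertia}. This settles the tangential base points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
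By \cite[Corollary B]{KRS2}, the matrix coefficients of the motivic path spaces of punctured lines over $K$ span the Hopf algebra of mixed Tate motives over $K$. These path spaces, with the Tate motives, therefore generate that category under sums, tensor products, duals and subquotients. The Hodge realization is an exact tensor functor. We conclude by Theorem \ref{poly} and Lemma \ref{tannaka}.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The proof does not give the same result for $\xx_\gamma$ itself. Passing to the quotient by $\Lambda$ is what makes the diagonal entries of $X$ vanish, in addition to those of $Y$. Proposition \ref{rigid} needs both conditions.
\item The rank $n$ given by Proposition \ref{rigid} is large, and $N$ comes from Serre vanishing. We do not know the smallest $n$ for which a dilogarithm, or $\zeta(3)$, occurs.
\end{enumerate}
\end{rem}

\section*{Appendix: Proof of Proposition \ref{gen}}

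The argument is a version for sheaves of DeBacker's descent for invariant distributions \cite{DB}.

Fix an upper bound for $r$. Up to conjugacy, there are finitely many pairs $(\mathbf P,V)=(\mathbf G_v,\kg_{v,-r})$. Define the depth $r_0$ of a pair as the infimum of the numbers $r\ge0$ in its presentations of this form. We argue by induction on the depth. Taking a limit of presentations, we find a point $v$ such that
$$
\mathbf P\subset\mathbf G_v,\qquad\kg_{v,-r_0+}\subset V\subset\kg_{v,-r_0}.
$$
Let $\mathsf G$ be the reductive quotient of $\mathbf G_v$, and let $\mathsf P$ be the image of $\mathbf P$ in it. Let $\mathsf V=\kg_{v,-r_0}/\kg_{v,-r_0+}$, and let $\overline V$ be the image of $V$. Let $\mathsf N$ be the nilpotent cone of $\mathsf V$ if $r_0>0$, and let $\mathsf N=\mathsf V$ if $r_0=0$.

An element of $\kg_{v,-r_0}$ with integral eigenvalues has its image in $\mathsf N$. Pullback and direct image therefore define an exact functor $\operatorname{Ind}$ from constructible complexes on $[\mathsf N/\mathsf G]$ to sheaves on $\kC_G$. By base change, $\cS(\mathbf P,V)=\operatorname{Ind}(\mathcal F)$, where $\mathcal F$ is the $!$-restriction to $\mathsf N$ of the direct image of $\omega$ under $\mathsf G\times^{\mathsf P}\overline V\to\mathsf V$.

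Suppose $r_0=0$. Then $\overline V\supset\operatorname{Lie}(\mathsf P)$, so the Fourier transform of $\mathcal F$ is supported on the nilpotent cone. In type $A$, every simple equivariant perverse sheaf on that cone is a summand of the Springer sheaf. Hence $\mathcal F$ is generated by the finite Grothendieck--Springer sheaf, whose image under $\operatorname{Ind}$ is $\cS$.

Suppose $r_0>0$. Then $\mathsf V$ is a representation space of a union of cyclic and linear quivers. So $\mathsf N$ has finitely many orbits, all with connected stabilizers. By the graded Jacobson--Morozov theorem, each orbit closure is the image of a proper map
$$
\mathsf G\times^{\mathsf P_\chi}\mathsf V_{\ge2}\to\mathsf N
$$
which is an isomorphism over the orbit. Here $\chi$ is a cocharacter of $T$, $\mathsf P_\chi$ is its parabolic subgroup, and $\mathsf V_{\ge2}$ is the sum of the weight spaces of weights at least $2$. By induction on the orbits, the direct images of $\omega$ under these maps generate all constructible complexes on $[\mathsf N/\mathsf G]$. Their images under $\operatorname{Ind}$ are the sheaves
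$$
\cS(\mathbf G_{v+\epsilon\chi},\ \kg_{v+\epsilon\chi,\,-r_0+2\epsilon}),\qquad 0<\epsilon\ll1.
$$
These have depth less than $r_0$, so they lie in $\langle\cS\rangle$ by induction. \qed

\end{document}
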